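# The C^∞ closing lemma for geodesic flows on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a C^∞-generic Riemannian metric on a closed surface, closed geodesics are dense and equidistributed in the unit tangent bundle. This holds within every conformal class. The same conclusion holds for natural Hamiltonian systems on a closed surface with a generic potential, and for billiards in the square or the equilateral triangle with a generic refractive index.

## 1. Introduction

### Previous results

The p-widths of a closed surface are realized by closed geodesics [CM], and those of a convex polygon by billiard trajectories [CC]. A principal use of such theorems is to combine them with the Weyl law [LMN] to learn how these objects are distributed.

This method controls positions, but gives only partial information about directions. Marques, Neves and Song [MNS] proved that minimal hypersurfaces generically equidistribute in the manifold, and asked about equidistribution of their tangent planes. For geodesics, the corresponding question contains the closing problem raised by Pugh and Robinson [PR, §10]: can a small perturbation of the metric create a closed geodesic near a given unit vector? The difficulty is that a perturbation of the metric cannot be localized in phase space.

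To my knowledge, the best previous general results are these.

- Rifford [R] closed geodesics, in every dimension, by perturbations of the metric that are small in C¹. The problem has remained open in C^r for r ≥ 2.
- Irie [I1] proved that the closed geodesics of a C^∞-generic metric on a surface M are dense *in M*. Equidistribution in M is due to Li–Staffa [LS] and Liu–Liu [LL].
- Results in phase space are known when non-Riemannian perturbations are allowed: for contact forms in dimension three [I1, I2] and for Finsler surfaces [Ch]. Similarly, De Rosa and Halavati [DH] obtain equidistributed tangent planes for hypersurfaces that are stationary for anisotropic perturbations of area.
- Han [Ha] showed that if the geodesic flow of a surface is ergodic, then Liouville measure is the only invariant measure with uniform projection to M. This fails without ergodicity, for example on a flat torus.

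### New results

Let (M,g) be a closed connected smooth Riemannian surface. Let G be a finite group of isometries, possibly trivial, and let $C^\infty_G$ be the space of G-invariant smooth functions. *Generic* means belonging to a residual set in the C^∞ topology.

The periodic orbits of a flow *equidistribute* with respect to a probability measure m if there are periodic orbits $\gamma_1,\gamma_2,\dots$, repetitions allowed, with periods $T_i$, such that

$$\frac{\sum_{i\le n}\int_{\gamma_i}\Psi\,dt}{\sum_{i\le n}T_i}\longrightarrow\int\Psi\,dm\qquad\text{for every continuous }\Psi .$$

**Theorem A.** *For generic $u\in C^\infty_G$, the closed geodesics of $e^{2u}g$ equidistribute in the unit tangent bundle with respect to Liouville measure. In particular, they are dense in the unit tangent bundle. The same holds for a generic metric in the space of all smooth metrics on M.*

**Corollary (closing lemma).** *For every nonzero $v\in TM$ there are metrics arbitrarily C^∞-close to g for which v is tangent to a closed geodesic.*

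Theorem A follows from a result about the Hamiltonians $H_V(x,v)=\frac12|v|^2+V(x)$.

**Theorem B.** *Let $E\subset\mathbb R$ be countable. For generic $V\in C^\infty_G$, every $e\in E$ with $e>\min V$ is a regular value of $H_V$, and the periodic orbits equidistribute in $\{H_V=e\}$ with respect to Liouville measure. In particular, for generic V the periodic orbits are dense in TM.*

The square and the equilateral triangle are quotients of flat tori by finite reflection groups. Theorem A therefore applies to these billiard tables. For a generic conformal factor whose even reflection is smooth, periodic billiard trajectories equidistribute in position and direction. A trajectory that hits a vertex is continued by unfolding, as in [CC, §4].

I do not claim that these orbits realize p-widths. I also do not treat perturbations of the boundary of a Euclidean table.

### Method

The one deep input is the Weyl law for contact three-manifolds [CHR, H2]. As in [I2, MNS], differentiating a Weyl law with respect to the metric gives a limit ν of combinations of closed geodesics whose projection to M is uniform.

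We differentiate in additional directions, by adding to length a multiple of the number of crossings with a fixed closed geodesic γ. This singular perturbation is not Riemannian. However, it leaves the geodesics unchanged, because it is given by a closed 1-form on the complement of the two lifts of γ. We deduce that ν crosses every nondegenerate closed geodesic at least as often as Liouville measure does.

Since ν is itself a limit of such geodesics, it crosses *itself* at least as often as Liouville measure does. Among reversible measures with uniform projection, Liouville measure is the unique maximizer of self-crossings. Hence ν is Liouville measure.

The singular perturbation is a contact version of symplectic inflation [LM]. Relations between action and linking were studied in [H1, BHS]. The crossing form is dual to Birkhoff's annuli, and the crossing pairing is modelled on Bonahon's intersection form [B].

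## 2. A Weyl law argument with poles

For a contact form λ on a closed three-manifold Y, orient Y by $\lambda\wedge d\lambda$ and put $\operatorname{vol}(\lambda)=\int\lambda\wedge d\lambda$. The *action* of a closed Reeb orbit α is $\int_\alpha\lambda$. A simple closed orbit is *nondegenerate* if its linearized return map does not have eigenvalue 1. No condition is imposed on its iterates.

By [H2, Theorems 1.14 and 1.19], there are invariants $c_k(\lambda)\in(0,\infty)$ of (Y,λ), for k ≥ 1, with the following properties.

1. $c_k(a\lambda)=a\,c_k(\lambda)$ for constants a > 0, and $c_k(e^h\lambda)\ge c_k(\lambda)$ for functions h ≥ 0.
2. $c_k(\lambda)$ is a finite sum of actions of simple closed Reeb orbits, with repetitions allowed.
3. $c_k(\lambda)^2/k\to2\operatorname{vol}(\lambda)$ as k → ∞.

A dot on a family of forms denotes the derivative in the family parameter.

**Lemma 2.1.** *Let $\lambda_s$, $s\in[s_0,s_1]$, be a smooth path of contact forms. Let $\kappa\in\mathbb R$ and $A>\sup_s c_k(\lambda_s)$. Suppose that*

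$$\int_\alpha\dot\lambda_s<\kappa\int_\alpha\lambda_s$$

*for every s and every closed Reeb orbit α of $\lambda_s$ of action at most A. Then*

$$\log c_k(\lambda_{s_1})-\log c_k(\lambda_{s_0})\le\kappa(s_1-s_0).$$

*Proof.* By Gray stability we may assume $\lambda_s=e^{h_s}\lambda$. The hypothesis is unchanged, since a Lie derivative of $\lambda_s$ integrates to zero over its closed Reeb orbits. By property 1, $\log c_k(e^h\lambda)$ is 1-Lipschitz in h for the uniform norm.

By Arzelà–Ascoli, the hypothesis persists under C^∞-small perturbations of the path. We may therefore assume that, for almost every s, all simple orbits are nondegenerate. This is the standard parametric transversality statement, as in [I2]: the normal derivative of $h_s$ along a simple orbit can be varied freely, so for a generic path the pairs (s, simple orbit) form a 1-manifold, and Sard's theorem applies to its projection to s.

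The nondegenerate orbits lie on countably many smooth local branches. Along a branch α(s), the action has derivative $\int_{\alpha(s)}\dot\lambda_s$. By property 2, at almost every s the Lipschitz function $c_k(\lambda_s)$ agrees with one of countably many finite sums of these action functions. Two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. Thus $\frac d{ds}c_k\le\kappa c_k$ almost everywhere. ∎

Now let $\lambda_s$, for small s ≥ 0, be a smooth family of contact forms with Reeb fields $R_s$. Let L be a link, possibly empty, whose components are closed orbits of every $R_s$.

A closed 1-form β on Y∖L has *positive poles* if each component of L has tubular coordinates $(\tau,re^{i\theta})$ such that:

- along r = 0, $R_0$ is a positive multiple of $\partial_\tau$, and $d\lambda_0$ is a positive multiple of $r\,dr\wedge d\theta$;
- $\beta-a\,d\theta$ extends smoothly across r = 0 for some constant a > 0.

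Because $R_s$ is smooth and tangent to L,

$$|dr(R_s)|\le Cr,\qquad |d\theta(R_s)|\le C,\qquad |d\theta(R_s-R_0)|\le Cs. \tag{1}$$

In particular, $\beta(R_s)$ is bounded.

**Proposition 2.2.** *Let β have positive poles. There is a constant K, depending on $\lambda_0$ and β but not otherwise on the family, with the following property. Suppose that*

$$I:=\int_Y(\dot\lambda_0+\beta)\wedge d\lambda_0>0,\qquad \int_\gamma\dot\lambda_0<-K\int_\gamma\lambda_0\ \text{ for each component }\gamma\text{ of }L. \tag{2}$$

*Then there are $s_j\to0$ and closed orbits $\alpha_j\subset Y\setminus L$ of $R_{s_j}$ such that*

$$\int_{\alpha_j}(\dot\lambda_{s_j}+\beta)\ge0 .$$

*Proof.* The positive constants C and c below are independent of s, δ and k.

**Step 1: smoothing.** Let χ be smooth and nondecreasing, equal to 0 near 0 and to 1 on [1/2,∞). Put $\chi_\delta(r)=\chi(r/\delta)$. Define smooth forms on Y by

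$$\beta_\delta=\beta-a(1-\chi_\delta)\,d\theta,\qquad \lambda_{s,\delta}=\lambda_s+s\beta_\delta ,$$

where the correction is made in each tube. Thus $\beta_\delta=\beta$ outside {r < δ}.

In the tubes, define $S_s$ by $\iota_{S_s}(\lambda_s\wedge d\lambda_s)=r\,dr\wedge d\theta$. This is a positive multiple of $\partial_\tau$. After shrinking the tubes, $\lambda_s(S_s)\ge c$ and $d\tau(R_s)\ge c$. We have

$$d\lambda_{s,\delta}=\iota_W(\lambda_s\wedge d\lambda_s),\qquad W=R_s+wS_s,\qquad w=sa\chi_\delta'/r\ge0 .$$

By (1) and $d\theta(S_s)=0$, there is K depending only on $\lambda_0$, β and the tubes such that, for all small s,

$$|\beta_\delta(R_s)|\le K,\qquad|\beta_\delta(S_s)|\le K\lambda_s(S_s).$$

Since w ≥ 0, it follows that

$$|\beta_\delta(W)|\le K\lambda_s(W). \tag{3}$$

For sK ≤ 1/2 we obtain $\lambda_{s,\delta}(W)\ge\frac12\lambda_s(W)\ge c(1+w)$. So $\lambda_{s,\delta}$ is a contact form for s in an interval independent of δ. Its Reeb field is

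$$R_{s,\delta}=bR_s+bwS_s,\qquad b>0,\quad b(1+w)\le C. \tag{4}$$

**Step 2: estimates uniform in k.** We have $\partial_\delta\lambda_{s,\delta}=-(r^2/\delta)\,w\,d\theta$, which is supported in {r < δ}. By (1) and (4),

$$|(\partial_\delta\lambda_{s,\delta})(R_{s,\delta})|\le C\delta .$$

Lemma 2.1, applied in both directions, gives

$$|\log c_k(\lambda_{s,\delta})-\log c_k(\lambda_{s,\delta_0})|\le C\delta_0^2\qquad(0<\delta\le\delta_0). \tag{5}$$

Likewise $|(\partial_s\lambda_{s,\delta})(R_{s,\delta})|\le C$, so

$$c_k(\lambda_{s,\delta})\le Cc_k(\lambda_0). \tag{6}$$

**Step 3: some invariant increases.** By Stokes' theorem,

$$\operatorname{vol}(\lambda_{s,\delta})=\operatorname{vol}(\lambda_s)+2s\int\beta_\delta\wedge d\lambda_s+s^2\int\beta_\delta\wedge d\beta_\delta .$$

The last integrand equals $(\beta-a\,d\theta)\wedge a\chi_\delta'\,dr\wedge d\theta$, so its integral is bounded. In the tubes $|\beta_\delta|\le C/r$, which is integrable. Hence, uniformly in δ,

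$$\operatorname{vol}(\lambda_{s,\delta})=\operatorname{vol}(\lambda_0)+2s\int(\dot\lambda_0+\beta_\delta)\wedge d\lambda_0+O(s^2).$$

By dominated convergence, this is at least $\operatorname{vol}(\lambda_0)+Is$ for all small s and δ.

Fix an arbitrarily small $s_1>0$. Choose $\delta_0$ so that the error in (5) is less than $\frac14\log(1+Is_1/\operatorname{vol}(\lambda_0))$. Apply the Weyl law to the two fixed forms $\lambda_0$ and $\lambda_{s_1,\delta_0}$. Together with (5), it gives a single k such that

$$c_k(\lambda_{s_1,\delta})>c_k(\lambda_0)\qquad\text{for every }\delta\le\delta_0 .$$

Now use (6) and Lemma 2.1 with κ = 0. There is an A, independent of δ, such that for each δ we can find $s(\delta)\in[0,s_1]$ and a closed orbit $\alpha_\delta$ of $R_{s(\delta),\delta}$ of period at most A with

$$\int_{\alpha_\delta}(\dot\lambda_{s(\delta)}+\beta_\delta)\ge0. \tag{7}$$

**Step 4: the orbit avoids the smoothing region.** Suppose that $\alpha_\delta$ meets {r ≤ δ} along a sequence δ → 0. By (1) and (4), $|dr(R_{s,\delta})|\le Cr$. So the whole orbit lies in $\{r\le e^{CA}\delta\}$. It has bounded length, and τ increases along it.

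Pass to a subsequence on which $s(\delta)\to s$ and the orbit winds a fixed number n ≥ 1 of times along a fixed component γ. The radial homotopy from $\alpha_\delta$ to nγ has area tending to zero. Thus integrals of smooth 1-forms over $\alpha_\delta$ converge to their integrals over nγ. By (3) and (7),

$$0\le\int_{\alpha_\delta}(\dot\lambda_{s(\delta)}+K\lambda_{s(\delta)})\longrightarrow n\int_\gamma(\dot\lambda_s+K\lambda_s).$$

If $s_1$ is small, the limit is negative by (2). This is a contradiction.

So for small δ the orbit $\alpha_\delta$ avoids {r ≤ δ}. Along it, $W=R_{s(\delta)}$ and $\beta_\delta=\beta$. Since $s_1$ was arbitrarily small, (7) proves the proposition. ∎

## 3. Periodic orbits and crossings

Until Section 6, M is oriented and the energy is 0. The group G need not preserve orientation. Let

$$\mathcal V=\{V\in C^\infty_G:\ \min V<0\text{ and }0\text{ is a regular value of }V\}.$$

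This is an open subset of $C^\infty_G$. For $V\in\mathcal V$, put $\Omega=\{V<0\}$ and $Y=\{H_V=0\}$.

Identify TM with T\*M, with symplectic form $\omega=dp\wedge dq$. Let X be the Hamiltonian field on Y and $\varphi_t$ its flow. The *trajectory* $x_v(t)$ is the projection of $\varphi_t(v)$ to M.

The Liouville probability measure on Y is

$$m=\frac{d\mathrm{area}\;d\psi}{2\pi|\Omega|},$$

where ψ is the angle of the velocity. A measure has *uniform projection* if its projection to M is normalized area on Ω. It is *reversible* if it is invariant under v ↦ −v.

We use three elementary facts.

- In Ω, trajectories are reparametrized geodesics of the Jacobi metric −2Vg.
- If two trajectories have linearly dependent velocities at a common point, then their orbits agree up to time reversal.
- For small $\varepsilon_0>0$, the primitive $\Lambda=p\,dq-\varepsilon_0\,d\langle v,\nabla V\rangle$ of ω satisfies
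$$\Lambda(X)=|v|^2-\varepsilon_0\nabla^2V(v,v)+\varepsilon_0|\nabla V|^2>0\quad\text{on }Y.$$
Thus $\lambda_0=\Lambda|_Y$ is a contact form whose Reeb field is a positive multiple of X.

For a periodic orbit γ, let $\mu_\gamma$ be its invariant probability measure. Let $\mathcal P(V)$ be the weakly closed convex hull of the measures $\mu_\gamma$ with γ ⊂ Y nondegenerate. Our goal is to show that $m\in\mathcal P(V)$ for generic V.

**Lemma 3.1.** *There is a residual set $\mathcal R\subset\mathcal V$ with the following property. Suppose that $V\in\mathcal R$, that $V_j\to V$ in $\mathcal V$, and that $\alpha_j$ are periodic orbits of $H_{V_j}$ of energy zero with $\mu_{\alpha_j}\to\mu$. Then $\mu\in\mathcal P(V)$.*

*Proof.* We first show that any simple periodic orbit γ can be made nondegenerate by an arbitrarily small invariant perturbation that preserves it.

Choose a small disc in Ω that meets the union of the G-translates of its trajectory in a single embedded arc of that trajectory. Multiply the squared distance to this arc by a nonnegative bump function in the disc, and sum over G. The resulting function U ≥ 0 vanishes along the trajectory. Its Hessian there is nonnegative, and is positive in the normal direction along a subarc.

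The orbit γ persists for V + sU. Let $P_s$ be its linearized return map on the symplectic plane $TY/\mathbb RX$, and put $Q=P_0^{-1}\partial_sP_s|_{s=0}$. Variation of constants gives

$$\omega(\xi,Q\xi)=\int_\gamma\nabla^2U(J_\xi,J_\xi)\,dt ,$$

where $J_\xi$ is the position component of the linearized solution with initial value ξ. If $J_\xi$ is tangent to the trajectory along a subarc, then $\xi\in\mathbb RX$. So this quadratic form is positive definite, and in particular det Q > 0.

Suppose that $P_0$ has eigenvalue 1. There are two cases.

- If $P_0=\mathrm{Id}$, then $\det(P_s-\mathrm{Id})=s^2\det Q+O(s^3)$.
- Otherwise $P_0=\mathrm{Id}\pm\omega(\xi,\cdot)\,\xi$ with ξ ≠ 0. Since Q is traceless, $\partial_s\operatorname{tr}P_s|_{s=0}=\pm\omega(\xi,Q\xi)\ne0$.

In both cases γ is nondegenerate for small s > 0.

Now take a countable base $\{O_i\}$ for the weak topology on probability measures on TM. Let $\mathcal U_i\subset\mathcal V$ be the open set of potentials having a nondegenerate orbit of energy zero with measure in $O_i$. The set

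$$\mathcal R=\mathcal V\setminus\bigcup_i\partial\mathcal U_i$$

is residual. In the situation of the lemma, suppose $\mu\in O_i$. By the first part, $V_j\in\overline{\mathcal U_i}$ for large j. Hence $V\in\overline{\mathcal U_i}$, and so $V\in\mathcal U_i$. Every neighbourhood of μ therefore meets $\mathcal P(V)$. ∎

For an invariant probability measure ν on Y and a smooth path σ in M, define the *crossing rate*

$$N_\nu(\sigma)=\int_Y\#\{(t,t'):\ 0\le t<1,\ x_v(t)=\sigma(t')\}\,d\nu(v).$$

For a periodic orbit γ, $N_\nu(\gamma)$ refers to its trajectory over one minimal period. The flux of m through a piece σ of a trajectory is given by Crofton's formula. Since |sin ψ| has mean 2/π, it reads

$$N_m(\sigma)=\frac2{\pi|\Omega|}\int|\dot\sigma|^2\,dt. \tag{8}$$

Let $L_\gamma\subset Y$ be the union of γ and its time reversal.

**Lemma 3.2.** *For each periodic orbit γ there is a closed 1-form $\beta_\gamma$ on $Y\setminus L_\gamma$, with positive poles, such that*

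$$\int\beta_\gamma(X)\,d\nu=N_\nu(\gamma)$$

*for every invariant probability measure ν with $\nu(L_\gamma)=0$.*

*Proof.* If the velocity of γ never vanishes, its trajectory is a closed immersed curve c, and $L_\gamma$ has two components.

Otherwise γ is a *brake orbit*: it runs back and forth along an arc c with endpoints on {V = 0}, and $L_\gamma=\gamma$. Near a turning time t = 0 the trajectory is even in t. It is therefore a smooth function of t², with derivative −∇V/2 ≠ 0. So c is immersed up to its endpoints, and we extend it slightly into {V > 0}.

Take Fermi coordinates (τ,y) on a thin immersed strip around c. The momentum conjugate to y is $p_y=\dot y$. Let $\widehat Y$ be the zero energy level of the system pulled back to the strip. The natural map $\widehat Y\to Y$ is a local diffeomorphism. In the brake case, $\widehat Y$ is empty near the ends of the strip.

Let η(y) be a compactly supported cutoff equal to 1 near 0. On $\widehat Y$ define

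$$z=\eta(y)\,p_y+iy .$$

The zero set of z is $\{y=p_y=0\}$, and it maps bijectively onto $L_\gamma$. Along it, X is tangent to the $(\tau,p_\tau)$-plane, so

$$T\widehat Y=\mathbb RX\oplus\operatorname{span}(\partial_y,\partial_{p_y}).$$

Thus $z=re^{i\theta}$ is a transverse coordinate, and along the zero set $\omega|_{T\widehat Y}=dp_y\wedge dy=r\,dr\wedge d\theta$.

Where η = 0, z is purely imaginary. Hence the closed form $\frac1\pi d\arg z$ vanishes outside a compact subset of $\widehat Y$. Summing it over preimages defines a closed form β on $Y\setminus L_\gamma$ with positive poles.

Let $\vartheta\in[0,1)$ represent $\frac1\pi\arg z$ modulo 1. Summing $\vartheta-\frac12$ over preimages defines a bounded function u on $Y\setminus L_\gamma$. Along an orbit outside $L_\gamma$, arg z is a multiple of π exactly when y = 0, and at such times

$$\frac d{dt}\arg z=\frac{\dot y^2}{|z|^2}=1 .$$

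So ϑ jumps by −1 at each crossing of c, in either direction. The number of crossings during (0,1] is therefore

$$\int_0^1\beta(X)(\varphi_tv)\,dt+u(v)-u(\varphi_1v).$$

Integrate against ν and use invariance. Take $\beta_\gamma=\beta$, or $\beta_\gamma=2\beta$ for a brake orbit. ∎

We use the same form for γ and its reversal.

## 4. A limit measure with many crossings

**Proposition 4.1.** *For $V\in\mathcal R$ there is a reversible $\nu\in\mathcal P(V)$ with uniform projection such that*

$$N_\nu(\gamma)\ge N_m(\gamma)\quad\text{for every nondegenerate periodic orbit }\gamma. \tag{9}$$

*Proof.* The function $\beta_\gamma(X)$ is bounded. Extend it to an upper semicontinuous function $b_\gamma$ on Y by setting it equal to its supremum on $L_\gamma$. Let $\mathcal C$ be the convex cone of finite sums

$$\Psi=f(x)+\sum_ia_ib_{\gamma_i},$$

where $f\in C^\infty_G$, $a_i>0$, and the $\gamma_i$ are nondegenerate. The sum may be empty.

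**Claim.** If $\Psi\in\mathcal C$ and $\int\Psi\,dm>0$, then $\int\Psi\,d\mu\ge0$ for some $\mu\in\mathcal P(V)$.

Put $L=\bigcup L_{\gamma_i}$ and $\beta=\sum a_i\beta_{\gamma_i}$. Let K be the constant of Proposition 2.2, which does not depend on f. The G-translates of the projection of L form a compact set of zero area. We can therefore decrease f near this set, keeping $\int\Psi\,dm>0$, until

$$\int_\gamma f\,dt<-K\int_\gamma\lambda_0\quad\text{for every component }\gamma\text{ of }L .$$

It suffices to prove the claim for this smaller Ψ.

Let $Y_s=\{H_{V-sf}=0\}$. By nondegeneracy, L continues smoothly to a link $L_s\subset Y_s$ of periodic orbits. By isotopy extension, choose a smooth family of diffeomorphisms $\Phi_s:Y\to Y_s$ with $\Phi_0=\mathrm{id}$ and $\Phi_s(L)=L_s$. Put $\lambda_s=\Phi_s^*\Lambda$, and let $X_s$ be the pullback of the Hamiltonian field. For small s, $\lambda_s$ is a contact form whose Reeb field is a positive multiple of $X_s$.

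Differentiating $H_{V-sf}\circ\Phi_s=0$ gives $dH_{V-sf}(\partial_s\Phi_s)=f\circ\Phi_s$. By Cartan's formula,

$$\dot\lambda_s(X_s)=f\circ\Phi_s+X_s\big(\Lambda(\partial_s\Phi_s)\big). \tag{10}$$

The last term has mean zero for every $X_s$-invariant measure. Contracting the Liouville volume form with X gives a positive constant multiple of $d\lambda_0$. Hence $\int(\dot\lambda_0+\beta)\wedge d\lambda_0$ is a positive multiple of $\int\Psi\,dm$. Both conditions in (2) now follow from (10).

Proposition 2.2 and (10) give $s_j\to0$ and periodic orbits $\alpha_j\subset Y\setminus L$ of $X_{s_j}$ with

$$\int\big(f\circ\Phi_{s_j}+\beta(X_{s_j})\big)\,d\mu_{\alpha_j}\ge0 .$$

As in (1), the integrand converges to Ψ uniformly on Y∖L. A subsequence of $\mu_{\alpha_j}$ converges to a measure μ. By Lemma 3.1, applied to the orbits $\Phi_{s_j}(\alpha_j)$, we have $\mu\in\mathcal P(V)$. Upper semicontinuity gives $\int\Psi\,d\mu\ge0$, which proves the claim.

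In particular, $\mathcal P(V)$ is nonempty. Adding constants to Ψ, we obtain

$$\sup_{\mu\in\mathcal P(V)}\int\Psi\,d(\mu-m)\ge0\qquad\text{for every }\Psi\in\mathcal C. \tag{11}$$

Given $\Psi_1,\dots,\Psi_n\in\mathcal C$, consider the set of $y\in\mathbb R^n$ for which some $\mu\in\mathcal P(V)$ satisfies $y_i\le\int\Psi_i\,d(\mu-m)$ for all i. This set is closed and convex. If it omitted 0, a strictly separating functional would have nonnegative coefficients and would contradict (11).

Thus the closed subsets $\{\mu:\int\Psi\,d(\mu-m)\ge0\}$ of the compact set $\mathcal P(V)$ have the finite intersection property. Let ν belong to all of them.

Taking Ψ = ±f shows that $\int f\,d\nu=\int f\,dm$ for all $f\in C^\infty_G$. In particular $\nu(L_\gamma)=0$ for every γ. Taking $\Psi=b_\gamma$ and applying Lemma 3.2 gives (9).

Finally, average ν over G and over time reversal. This preserves (9) and membership in $\mathcal P(V)$. The result is reversible and has uniform projection. ∎

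## 5. Rigidity

**Proposition 5.1.** *Let $V\in\mathcal V$. If $\nu\in\mathcal P(V)$ is reversible, has uniform projection and satisfies (9), then ν = m.*

*Proof.* Disintegrate ν into probability measures $\nu_x$ on the velocity circles over x ∈ Ω. For $w\in T_xM$, define

$$F(x,w)=\frac1{|\Omega|}\int|v\wedge w|_g\,d\nu_x(v),$$

with F = 0 outside Ω. This function is measurable in x, uniformly Lipschitz in w, and at most C|w|. The main task is to prove

$$\int_YF\,d\nu\ge\frac2{\pi|\Omega|}\int_Y|v|^2\,d\nu. \tag{12}$$

Formally, (12) is (9) with γ replaced by ν. Since F need not be continuous, we justify the limit by constructing continuous upper bounds for crossing rates.

**Step 1: three estimates.**

(a) The set of v for which $x_v([0,1])$ meets a given ball of small radius δ has ν-measure at most Cδ.

Indeed, speeds are bounded, so such a trajectory spends time at least cδ in the doubled ball during [0,2]. By invariance and uniform projection, the mean time spent there is at most Cδ². In particular, ν-almost every trajectory misses any given point.

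(b) Let σ be a compact path in a coordinate chart, and let $\rho_\delta\ge0$ be a mollifier supported in {|ξ| < δ}, with δ small. Put $F_\delta(x,w)=\int\rho_\delta(\xi)F(x+\xi,w)\,d\xi$. This function is continuous, and

$$\int\rho_\delta(\xi)\,N_\nu(\sigma+\xi)\,d\xi=\int F_\delta(\sigma,\dot\sigma)\,dt. \tag{13}$$

To see this, apply the area formula to $(t,t')\mapsto x_v(t)-\sigma(t')$ and integrate in v. By invariance, the left side becomes

$$\iint\rho_\delta(x-\sigma(t'))\,|\det(v,\dot\sigma(t'))|\,d\nu(x,v)\,dt'.$$

By uniform projection, this equals the right side.

(c) For every piece σ of a trajectory, $N_\nu(\sigma)$ is at most $C_0$ times its duration, for a fixed constant $C_0$.

By subdivision we may work in a fixed finite atlas. Almost every trajectory meets σ only transversally, and only at interior values of both parameters. Such intersections persist under small translations of σ. Fatou's lemma gives

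$$N_\nu(\sigma)\le\liminf_{\xi\to0}N_\nu(\sigma+\xi),$$

and (13) gives the bound.

**Step 2: a uniform comparison.** Fix ε > 0. Cover {V ≤ −ε} by finitely many open sets $U_i\Subset B_i\Subset\Omega$, where each $B_i$ is a small strongly convex ball of the Jacobi metric lying in a chart. Each geodesic chord separates $B_i$ and is traversed in bounded time. Two distinct chords meet at most once.

Choose h > 0 so that the paths $\sigma_v=x_v|_{[0,h]}$ starting in $U_i$ stay in a fixed compact subset of $B_i$. We claim that for these paths, and all small δ,

$$N_\nu(\sigma_v)\le N_\nu(\sigma_v+\xi)+C_\varepsilon\delta\qquad(|\xi|<\delta). \tag{14}$$

Consider a chord that meets $\sigma_v$ but misses the coordinate δ-balls about its two endpoints. It crosses $\sigma_v$ exactly once, transversally, so it separates these two balls. It must therefore meet $\sigma_v+\xi$.

For almost every trajectory, each of its remaining chords also meets $\sigma_v$ at most once. Only a bounded number of its chords can reach the two balls in a unit of time. By (a), such chords occur at mean rate at most $C_\varepsilon\delta$.

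Now count crossings during [0,T], integrate against ν, divide by T and let T → ∞. Chords cut by the ends of the time interval contribute nothing in the limit. This proves (14).

**Step 3: passage to the limit.** Choose continuous functions $\chi_i\ge0$ supported in $U_i$, with $\sum\chi_i\le1$ and with equality on {V ≤ −ε}. Let $F^i_\delta$ be the mollification of F in the i-th chart. By (c), (13) and (14), the function $N_\nu(\sigma_v)/h$ is bounded above on Y by the continuous function

$$n_\delta(v)=\sum_i\frac{\chi_i(x)}h\int_0^hF^i_\delta(\varphi_tv)\,dt+\frac{C_\varepsilon\delta}h+C_0\Big(1-\sum_i\chi_i(x)\Big),$$

where x is the base point of v.

Let γ be a nondegenerate orbit of period T. Fubini's theorem, (9) and (8) give

$$\int n_\delta\,d\mu_\gamma\ge\frac{N_\nu(\gamma)}T\ge\frac2{\pi|\Omega|}\int|v|^2\,d\mu_\gamma .$$

The two outer integrands are continuous and $\nu\in\mathcal P(V)$. So the outer inequality also holds with ν in place of $\mu_\gamma$.

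By Lebesgue differentiation and the Lipschitz bound in w, for almost every x we have $F^i_\delta(x,w)\to F(x,w)$ for all w. Since ν is invariant with uniform projection, bounded convergence gives

$$\limsup_{\delta\to0}\int n_\delta\,d\nu\le\int F\,d\nu+C_0\,\nu\{V>-\varepsilon\}.$$

Letting ε → 0 proves (12).

**Step 4: Fourier series.** We have the uniformly convergent expansion

$$|\sin\psi|=\frac2\pi-\frac4\pi\sum_{k\ge1}\frac{\cos2k\psi}{4k^2-1}.$$

Write $\hat\nu_x(l)=\int e^{-il\psi}d\nu_x$, and recall that |v|² = −2V on Y. Then

$$\int F\,d\nu=\frac2{\pi|\Omega|}\int|v|^2\,d\nu-\frac4{\pi|\Omega|^2}\int_\Omega(-2V)\sum_{k\ge1}\frac{|\hat\nu_x(2k)|^2}{4k^2-1}\,d\mathrm{area}.$$

By (12), for almost every x we have $\hat\nu_x(l)=0$ for all even l ≠ 0. The odd coefficients vanish by reversibility. So $\nu_x$ is uniform for almost every x, and ν = m. ∎

## 6. Proofs of the main results

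Propositions 4.1 and 5.1 show that

$$m\in\mathcal P(V)\quad\text{for generic }V\in\mathcal V. \tag{15}$$

If M is nonorientable, apply this to its orientation cover, with the group of all lifts of elements of G. Nondegenerate orbits project to nondegenerate orbits, so (15) holds on M as well.

Statement (15) implies equidistribution. By rational approximation of the weights, there are finite lists of periodic orbits whose combined time averages converge to m. Concatenate these lists. Repeat the j-th list until its block has total period at least j times that of all earlier blocks together with one copy of the next list. The resulting sequence equidistributes.

**Proof of Theorem B.** For each e, the potentials having e as a regular value form an open set. This set is dense, by Sard's theorem and addition of constants. Apply (15) to V − e wherever e > min V, and intersect the resulting residual sets over e ∈ E. Liouville measure has full support, so taking E = ℚ gives density in TM. ∎

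**Proof of Theorem A.** The map $u\mapsto V=-\frac12e^{2u}$ is a homeomorphism onto an open subset of $\mathcal V$. The trajectories of energy zero are the geodesics of $e^{2u}g$, with arclength element $e^{2u}dt$. This time change turns m into the Liouville measure of $e^{2u}g$. The conformal statement therefore follows from (15).

Now consider all metrics on M, and fix a distance inducing the weak topology on probability measures on TM. Consider the metrics for which some finite convex combination of nondegenerate closed geodesic measures is at distance less than 1/j from Liouville measure. This set is open by the implicit function theorem. It is dense by (15), applied in each conformal class with G trivial. Intersecting over j completes the proof. ∎

**Proof of the Corollary.** By Theorem A, choose g′ close to g whose closed geodesics are dense in the unit tangent bundle. Choose v′ tangent to one of them and as close to v as we wish. There is a diffeomorphism, C^∞-close to the identity, whose derivative sends v to v′. Pull g′ back by it. ∎
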